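# Associated varieties of irreducible representations of real classical groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G_{\mathbb R}$ be $U(p,q)$, $O(p,q)$, $Sp(2n,\mathbb R)$, $Sp(p,q)$ or $O^*(2n)$. We determine exactly which unions of nilpotent orbit closures are associated varieties of irreducible Harish-Chandra modules of $G_{\mathbb R}$, with no restriction on the infinitesimal character. In suitable coordinates on the orbit graph they are boxes, each side of which is one value, two consecutive values, or unrestricted. We also prove that all multiplicities in the associated cycle of an irreducible module are equal, and that every variety on the list comes from a unitary representation.

## 1. Introduction

Let $G_{\mathbb R}$ be one of the five groups above, and $(G,K)$ the corresponding complex symmetric pair, of type AIII, BDI, CI, CII or DIII respectively. Write $\mathfrak g=\mathfrak k\oplus\mathfrak s$, and let $N$ be the dimension of the defining representation $V$ of $G$. The nilpotent $K$-orbits $\mathbb O_T\subset\mathfrak s$ are indexed by signed Young diagrams $T$. The orbit $\mathbb O_T$ lies in the $G$-orbit $\mathcal O_\lambda$, where $\lambda$ is the shape of $T$.

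An irreducible $(\mathfrak g,K)$-module $X$ has an associated cycle [Vo]
$$AC(X)=\sum_{T\in S(X)}m_T(X)\,[\mathbb O_T],\qquad m_T(X)>0 .$$
The diagrams in $S(X)$ have a common shape, which we call the shape of $X$. By [SV], this cycle is the leading term of the character of $X$ at the identity, and $S(X)$ describes the wave front set.

Nishiyama, Trapa and Wachi [NTW] organize the diagrams of a given shape into an *orbit graph*, whose edges record adjacency in codimension one. They conjecture that $S(X)$ is connected, and prove for $U(p,q)$ that every connected component has the form $S(X)$. Both statements belong to one question: **which sets of diagrams have the form $S(X)$?** We answer it for all five families.

Call a row length $k\ge0$ *neutral* if it is even in types BDI and CII, or odd in types CI and DIII. No length is neutral in type AIII. Rows of neutral length come in pairs with opposite first signs. A *height* of $\lambda$ is a positive column length. For a height $h$, put
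$$b_T(h)=\text{the sum of the first signs of the top $h$ rows of $T$}.$$
These integers determine $T$. We call $h$

- *free* if $\lambda_h-\lambda_{h+1}$ is even and $\lambda_h$ is not neutral;
- *defective* if the type is BDI or CI and $h\not\equiv N \pmod 2$.

The orbit $\mathcal O_\lambda$ is special exactly when each defective height is the length of an even number of columns [CM, §6.3].

A *box* is a nonempty set
$$S=\{\,T\text{ of shape }\lambda \mid b_T(h)\in I_h\text{ for every height }h\,\},$$
where each $I_h$ is one of the following:

(a) a single integer;

(b) a pair $\{u,u+2\}$, allowed only if $h$ is defective;

(c) all of $\mathbb Z$, allowed only if $h$ is free.

The box is *thin* if (c) is not used. We write $[S]=\sum_{T\in S}[\mathbb O_T]$.

**Theorem 1.1.**

1. *If $X$ is irreducible, then its shape is special, and $AC(X)=m\,[S]$ for a box $S$ and a positive integer $m$.*
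2. *Conversely, every box of special shape is $S(X)$ for an irreducible unitary $X$.*

If $X$ has the infinitesimal character of a finite-dimensional representation of $G$, the box is thin (Theorem 5.2). Combining Theorem 1.1 with Lemma 3.1, we get

**Corollary 1.2.**

1. *All coefficients in the leading term of an irreducible character are equal.*
2. *The wave front set of any irreducible representation is that of an irreducible unitary representation.*
3. *The set $S(X)$ is connected, as conjectured in [NTW], and it contains every shortest path between two of its vertices.*

**Example 1.3.** For $Sp(2n,\mathbb R)$ and $\lambda=(2^n)$, the orbit graph is a path with $n+1$ vertices. The sets $S(X)$ are the single vertices, the whole path, and, if $n$ is odd, the edges. No other subpath occurs at any infinitesimal character.

Several cases were known. For $U(p,q)$, $Sp(p,q)$ and $O^*(2n)$ at the trivial infinitesimal character, $S(X)$ is a single diagram [BV83], [Mc], [Tr07]. Barbasch, Ma, Sun and Zhu [BMSZ1], [BMSZ2] classified the special unipotent representations and computed their cycles recursively; their work is an essential input here. Representations with generic $L$-parameter are treated in [JLLMZ], and Adams and Vogan [AV] give an algorithm for an individual module.

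In §3 we study boxes under induction, building on the removal of two equal columns in [NTW]. In §4 we show that special unipotent representations give thin boxes, and we construct representations with a prescribed box. We pass to infinitesimal characters of good parity by a counting argument in §5, and to arbitrary ones by a study of characters in §6. Covering groups and exceptional groups are not treated.

## 2. Preliminaries

### 2.1. Signed Young diagrams

We have a grading $V=V^+\oplus V^-$ for which $\mathfrak s$ is the odd part of $\mathfrak g$. The *signature* of a graded space $E$ is $\dim E^+-\dim E^-$. A row of $T$ records a homogeneous Jordan chain of $e\in\mathbb O_T$, starting from the vector in $\ker e$. Let $c_1\ge c_2\ge\cdots$ be the column lengths of $\lambda$, and put
$$r_j=\operatorname{rank}e^j=c_{j+1}+c_{j+2}+\cdots,\qquad b_T(0)=0.$$

Suppose the type is BDI or CI. Then $c_j\equiv c_{j+1}\equiv r_j \pmod 2$ for neutral $j\ge1$, and $c_1\equiv N$ in type BDI. Hence $\lambda$ is special if and only if
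$$c_j=c_{j+1}\quad\text{for every neutral $j\ge 1$ with } r_j\not\equiv N \pmod 2. \tag{2.1}$$
In particular, *the defective heights of a special shape are free*. Let $s_j(T)$ be the signature of $V/\ker e^j$. Summing over columns gives
$$s_j(T)=(-1)^jb_T(c_j)=(-1)^jb_T(c_{j+1})\qquad(j\ge1\text{ neutral}). \tag{2.2}$$

### 2.2. Coherent families

For $O(p,q)$ we apply the general theory to $SO(p,q)$. The cycle or character of an $SO(p,q)$-module will mean that of the induced $O(p,q)$-module. By Clifford theory, the irreducible modules of the two groups then have the same cycles up to a factor $2$.

A coordinate of an infinitesimal character has *good parity* if it is congruent modulo $\mathbb Z$ to the coordinates of $\rho$. A module has good parity if all its coordinates do. We use the following known facts.

**(A)** An irreducible $X$ is a dominant value of a coherent family $\Psi_X$ whose dominant values are irreducible or zero, and nonzero at regular parameters. For dominant $\nu$ we have $AC(\Psi_X(\nu))=p_X(\nu)Z_X$. Here $p_X$ is a positive multiple of the Goldie rank polynomial, and $Z_X$ is a fixed cycle with coefficient sum $1$. See [Ch] and [BMSZ1, §4].

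**(B)** The families $\Psi_X$ of good parity form a basis of the coherent continuation representation $\mathrm{Coh}$ of the Weyl group $W$. Those of shape $\lambda$ span a subquotient $\mathrm{Coh}_\lambda$, which is zero unless $\lambda$ is special. The Goldie rank polynomials attached to $\mathcal O_\lambda$ form a basis of its Springer representation $\sigma_\lambda$. The map $\Psi_X\mapsto p_X\otimes Z_X$ is $W$-equivariant on $\mathrm{Coh}_\lambda$, and all constituents of $\mathrm{Coh}_\lambda$ lie in the Lusztig family of $\sigma_\lambda$. See [BV83], [Mc] and [BMSZ1, §§3–4]. In type $D$ we use $\sigma_\lambda$ only when $\lambda$ has an odd row.

**(C)** Let $X$ be irreducible with regular infinitesimal character $(\nu',\nu_0)$, where $\nu_0$ consists of the coordinates of good parity. There are a Levi subgroup $GL(m,\mathbb D)\times G^0_{\mathbb R}$ and an irreducible $G^0_{\mathbb R}$-module $X_0$ with infinitesimal character $\nu_0$ such that, in the Grothendieck group, $X$ is an integral combination of modules $\operatorname{Ind}(I\boxtimes X_0)$ with $I$ standard. Here $\mathbb D$ is $\mathbb C$ for AIII, $\mathbb R$ for BDI and CI, and $\mathbb H$ otherwise. This is the factorization of the Kazhdan–Lusztig–Vogan matrix that holds because no integral root joins $\nu'$ to $\nu_0$. See [SpV], [ABV, Ch. 15] and [BMSZ1, §6].

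**(D)** In types AIII, CII and DIII, if $X$ has good parity, then $S(X)$ is a single diagram, and every diagram occurs. See [BV83], [Mc] and [Tr07, 5.2]. In type AIII every diagram occurs for a unitary derived functor module [BV83, Theorem 4.2].

The next lemma is a form of the principle that cycles are proportional along a cell. We include a proof; the use of Perron–Frobenius theory follows [KM].

**Lemma 2.1.** *For each cycle $Z$, the families $\Psi_X$ with $Z_X=Z$ span a $W$-submodule of $\mathrm{Coh}_\lambda$. If this submodule is nonzero, then $\Psi_X\mapsto p_X$ maps it onto $\sigma_\lambda$.*

*Proof.* Let $\theta_w$ $(w\in W)$ be the indecomposable projective functors at the infinitesimal character $\rho$. They act through the Kazhdan–Lusztig basis of $\mathbb Z[W]$, by nonnegative matrices. Put $a=\sum_w\theta_w$. The matrix of $a$ on the Goldie rank basis of $\sigma_\lambda$ is positive, because left and right cells in one two-sided cell always meet. Let $\phi$ be its positive eigenform, with eigenvalue $\kappa$, and put $\mu(X)=\phi(p_X)>0$. By (B),
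$$\sum_Y[aX:Y]\,\mu(Y)Z_Y=\kappa\,\mu(X)Z_X ,$$
where $Y$ runs over the irreducible modules of shape $\lambda$. So the numbers $[aX:Y]\mu(Y)/\kappa\mu(X)$ define a finite Markov chain for which $X\mapsto Z_X$ is harmonic. Recurrent classes are closed, and harmonic functions are constant on them. It therefore suffices to show that every $X$ is recurrent.

Choose a one-sided cell $\mathcal L\subset W$ such that $\theta_wX\ne0$ for $w\in\mathcal L$, while every summand of a composite $\theta_y\theta_w$ indexed outside $\mathcal L$ kills $X$. Then $\theta_w\mapsto\theta_wX$ is a nonnegative equivariant map from the cell module of $\mathcal L$ to $\mathrm{Coh}_\lambda$. Let $Y$ be an irreducible submodule of some $\theta_wX$, $w\in\mathcal L$. By adjunction $X$ is a quotient of $\theta_{w^{-1}}Y$, so $Y$ has shape $\lambda$.

The Perron vector of $a$ in the cell module thus maps to a nonnegative eigenvector involving $Y$. Applying $\mu$ shows that its eigenvalue is $\kappa$. It therefore gives a stationary measure charging $Y$, and $Y$ is recurrent. Since $Y$ leads to $X$, so is $X$. The last assertion follows from the irreducibility of $\sigma_\lambda$. ∎

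Let $\check{\mathcal O}$ be a nilpotent orbit of the dual group, and $\nu_{\check{\mathcal O}}$ half of its dominant Dynkin element. The maximal ideal with this infinitesimal character has as associated variety the closure of the Barbasch–Vogan dual of $\check{\mathcal O}$. The irreducible modules it annihilates are called *special unipotent* [BV85].

**Lemma 2.2.** *Suppose that $\mathcal O_\lambda$ is dual to $\check{\mathcal O}$ and that $\nu_{\check{\mathcal O}}$ has good parity. Then the cycle of any irreducible $X$ of good parity and shape $\lambda$ is proportional to that of a special unipotent representation attached to $\check{\mathcal O}$.*

*Proof.* The Goldie rank polynomial of the maximal ideal lies in $\sigma_\lambda$ and is nonzero at $\nu_{\check{\mathcal O}}$. By Lemma 2.1, there is $Y$ with $Z_Y=Z_X$ and $p_Y(\nu_{\check{\mathcal O}})\neq0$. Take $\Psi_Y(\nu_{\check{\mathcal O}})$. ∎

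## 3. Combinatorial description of boxes

### 3.1. Boxes in the orbit graph

By [NTW, §§4–5], two diagrams are adjacent exactly when their coordinates differ at a single free height $h$, and by $2$ (by $4$ in types CII and DIII). Such an edge reverses the signs of two rows with opposite first signs, of lengths $\lambda_h$ and $\lambda_{h+1}$. The second row is absent if $\lambda_{h+1}=0$, and both rows are doubled in types CII and DIII.

**Lemma 3.1.** *A box $S$ of special shape is connected, and contains every shortest path between two of its vertices.*

*Proof.* Let $T\ne T'$ lie in $S$. We may assume that $b_{T'}-b_T$ has a positive maximum. Among the heights attaining it, choose $h$ with $b_T(h)$ least. Since $I_h$ is not a single integer, $h$ is free.

Let $h^-$ be the next smaller height, or $0$. If all rows of length $\lambda_h$ in $T$ began with $+$, then $h^-$ would also attain the maximum, and $b_T(h^-)<b_T(h)$. So one of these rows begins with $-$. In the same way, some row of length $\lambda_{h+1}$ begins with $+$, unless $\lambda_{h+1}=0$. Thus an edge raises $b_T(h)$.

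By induction, $T$ and $T'$ are joined by a path on which every coordinate is monotone. All shortest paths must then be monotone, and monotone paths stay in $S$. ∎

### 3.2. Parabolic induction

Let $P$ be the parabolic subgroup defined by an isotropic subspace $E\subset V$ of dimension $h$, and let $G'$ be the classical group of $E^\perp/E$. In type AIII isotropy refers to the Hermitian form. Let $\mathcal O_\lambda$ be induced from an orbit $\mathcal O_{\lambda'}$ of $G'$. The fibre of
$$G\times_P(\overline{\mathcal O_{\lambda'}}+\mathfrak n)\longrightarrow\overline{\mathcal O_\lambda} \tag{3.1}$$
over $e\in\mathcal O_\lambda$ is as follows ([CM, Ch. 7], [Na]).

**(I)** If $\lambda'+(2^h)$ is a Jordan type for $G$, it equals $\lambda$. The fibre is one point, given by the span $E(e)$ of the first vectors of the top $h$ rows.

**(II)** Otherwise, $\lambda$ is obtained by adding $2$ to the first $h-1$ rows and $1$ to rows $h$ and $h+1$. The fibre has two points. They correspond to the two isotropic lines in the quadratic multiplicity space of these two rows.

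When $P$ is real, case (II) occurs only in types BDI and CI. Rows $h$ and $h+1$ of $\lambda'$ then form a neutral pair, possibly of length $0$.

**Lemma 3.2.** *Let $P$ be real, and $\chi$ a character of its general linear factor. Suppose that $AC(X')$ is a positive multiple of $[S']$, for a box $S'$ of special shape $\lambda'$. Then $\lambda$ is special, and $AC(\operatorname{Ind}(\chi\boxtimes X'))$ is a positive multiple of $[S]$ for a box $S$. In case* (I), *$S$ is the set of all $T$ that satisfy the conditions defining $S'$ at the heights of $\lambda'$.*

*Proof.* By [Ba, Corollary 5.0.10] and [SV], the multiplicity at a real element $e$ is a sum over the real points $E$ of the fibre of (3.1). Each point contributes the multiplicity of $X'$ at the element induced by $e$ on $E^\perp/E$.

Under the Kostant–Sekiguchi correspondence, the first sign of a row of length $k$ is the sign of $\langle v,(\sqrt{-1}\,e)^{k-1}v\rangle$. Here $v$ generates the Jordan block, and $\langle\,,\rangle$ is the invariant Hermitian form on $V$. Replacing $(v,k)$ by $(ev,k-2)$ leaves this number unchanged. So lengthening a row by $2$ preserves its first sign.

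In case (I), the single point of the fibre is real. Hence $m_T=m_{T'}(X')$, where $b_{T'}$ is the restriction of $b_T$ to the heights of $\lambda'$. Two equal columns have been added, so $\lambda$ is special and old free heights stay free. If $h$ is new and free, take $I_h=\mathbb Z$. If $h$ is new and not free, then $\lambda_h$ is neutral. In that case $b_T(h)=b_T(h^-)$, where $h^-$ is the next smaller height or $0$. Since $h^-$ is not free, this value is constant on $S$.

In case (II), both points are real if the two rows have opposite signs, and neither is real otherwise. So each $T'\in S'$ gives exactly one $T$, with doubled multiplicity. Let $h^-$ be the number of rows of $\lambda'$ longer than the neutral pair. Then $h^-$ is zero or a non-free height, and $h\pm1\equiv h^-\equiv N\pmod 2$ by (2.1). The new columns have lengths $h\pm1$, so $\lambda$ is special. We have $b_T=b_{T'}$ at the old heights, and $b_T(h\pm1)=b_{T'}(h^-)$ is constant. These equations also force the two rows to have opposite signs. Old free heights stay free, so $S$ is a box. ∎

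### 3.3. Cohomological induction

Exclude type AIII, and assume we are in case (I). Take $E$ graded. Its stabilizer $Q$ is then $\theta$-stable, and has real Levi subgroup $U(\dim E^+,\dim E^-)\times G'_{\mathbb R}$. Let $\mathcal R$ be cohomological induction from $Q$.

Let $X'$ be irreducible of shape $\lambda'$, and let $F$ be a sufficiently dominant irreducible finite-dimensional representation of the unitary factor. Then $\mathcal R(F\boxtimes X')$ is irreducible. It is unitary if $X'$ is unitary and $F$ is a character [KV, Chs. VIII–IX]. Its localization on $G/Q$ is supported on the closed $K$-orbit of $E$, so it determines that orbit and $X'$.

For $T$ of shape $\lambda$, let $T^\flat$ be obtained by removing the first and last boxes of the top $h$ rows.

**Lemma 3.3.** *The associated variety of $\mathcal R(F\boxtimes X')$ lies in $\overline{\mathcal O_\lambda}$. The multiplicity of $\mathbb O_T$ is $\dim F\cdot m_{T^\flat}(X')$ if $b_T(h)$ is the signature of $E$, and is zero otherwise.*

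*Proof.* Let $\mathfrak u$ be the nilradical of $\operatorname{Lie}Q$. Pull $\operatorname{gr}X'$ back to $K\times_{Q\cap K}(AV(X')+\mathfrak u\cap\mathfrak s)$, twist it by $F\otimes\det(\mathfrak u\cap\mathfrak s)$, and push it forward to $\mathfrak s$ in equivariant $K$-theory. The result is the class of $\operatorname{gr}\mathcal R(F\boxtimes X')$. Indeed, both classes have the $K$-character given by the Blattner formula [KV, Ch. V], and a class on the nilpotent cone is determined by its $K$-character [AV]. Compare [Tr05].

By (I), the fibre over $e\in\mathbb O_T$ is the point $E(e)$ if this is $K$-conjugate to $E$, and is empty otherwise. The space $E(e)$ has signature $b_T(h)$, and $e$ has diagram $T^\flat$ on $E(e)^\perp/E(e)$. ∎

## 4. Special unipotent representations for types BDI and CI

In this section $N>0$, the shape $\lambda$ is special, and we assume:

**(U)** There is no non-neutral $i\ge1$ with $c_i=c_{i+1}>0$ and $c_i\equiv N\pmod 2$.

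### 4.1. Towers of dual pairs

Let $\ell$ be the least neutral $j\geq1$ with $r_j=0$. For $0\le j\le\ell$, put
$$d_j=\begin{cases}r_j+1&\text{if $j$ is neutral and } r_j\not\equiv N \pmod 2,\\ r_j&\text{otherwise.}\end{cases}$$
For $1\le j\le \ell$, put $\check r_j=d_{j-1}-d_j+1$ if $j$ is neutral, and $\check r_j=d_{j-1}-d_j-1$ otherwise. Thus $\check r_j=c_j\pm1$ if $c_j\equiv N$, and $\check r_j=c_j$ if not. By (U), this sequence is weakly decreasing. It is the partition of a dual orbit $\check{\mathcal O}$, and $\nu_{\check{\mathcal O}}$ has good parity. The usual transpose-and-collapse rule shows that the dual of $\check{\mathcal O}$ is $\mathcal O_\lambda$.

A *tower* consists of the following data.

- Graded spaces $V_0=V,V_1,\dots,V_\ell$ with $\dim V_j=d_j$. For neutral $j$ the space $V_j$ is orthogonal, of some signature $t_j$. Otherwise it is symplectic.
- For each neutral $j$, a character $\varepsilon_j$ of the component group of $K_j=O(V_j^+)\times O(V_j^-)$. We write $\varepsilon_j^\pm$ for its value on a reflection of $V_j^\pm$.

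We put $\varepsilon_j=1$ for the other $j$. When $N$ is odd, the symplectic groups are replaced by their metaplectic covers.

Normalize the oscillator representations as in [BMSZ2]. The Fock model for the pair $(V_{j-1},V_j)$ is $Y_j=\mathbb C[\mathcal X_j]\otimes\zeta_j$, where $\mathcal X_j$ is the space of graded maps $x:V_{j-1}\to V_j$. The moment maps are $x^*x$ and $xx^*$. The character $\zeta_j$ is trivial on the orthogonal member. On the symplectic member it is $\det^{\pm t/2}$, where $t$ is the signature of the orthogonal member and the sign depends only on $j$. Define
$$\Pi_\ell=\varepsilon_\ell,\qquad \Pi_{j-1}=\varepsilon_{j-1}\otimes(Y_j\otimes\Pi_j)_{\mathfrak g_j,K_j},\qquad \Pi=\Pi_0 .$$

We say that $T$ *fits* the tower if, for every neutral $j$ with $1\le j\le\ell$,
$$\begin{cases}s_j(T)=t_j&\text{when }d_j=r_j,\\ y:=t_j-s_j(T)\in\{\pm1\}\text{ and }\varepsilon_j^{\,y}=1&\text{when }d_j=r_j+1.\end{cases} \tag{4.1}$$
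For $e\in\mathbb O_T$ we may then identify $V_j$ with $V/\ker e^j$, plus a line of sign $y$ in the second case. An element $g$ of the stabilizer $K_e$ induces $g_j\in K_j$, acting trivially on that line.

By (2.2), *the diagrams that fit a tower form a thin box or the empty set*.

### 4.2. The cycle of a tower

The following filtration argument is modelled on [LM].

**Proposition 4.1.** *The module $\Pi$ has finite length and infinitesimal character $\nu_{\check{\mathcal O}}$, and its associated variety lies in $\overline{\mathcal O_\lambda}$. The multiplicity of $\mathbb O_T$ is $1$ if $T$ fits the tower, and $0$ otherwise. In the first case the isotropy character is*
$$\chi(g)=\prod_{j=0}^\ell\varepsilon_j(g_j)\prod_{j=1}^\ell\zeta_j(g_{j-1},g_j). \tag{4.2}$$

*Proof.* The infinitesimal character is given by [Pr]. We prove the other statements for each $\Pi_j$ by descending induction. Let $\mathcal O_j\subset\mathfrak g_j$ be the nilpotent orbit whose $k$-th powers have rank $r_{j+k}$ for $k\ge1$.

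Let $x\in\mathcal X_j$ satisfy $e'=xx^*\in\overline{\mathcal O_j}$, and put $e=x^*x$. Then $\operatorname{rank}e^{k+1}\le\operatorname{rank}e'^k\le r_{j+k}$ for $k\ge1$. Also $\operatorname{rank}e\le r_j$. This is clear if $d_j=r_j$, and otherwise (2.1) gives
$$2\operatorname{rank}e\le d_{j-1}+\operatorname{rank}e^2\le r_{j-1}+r_{j+1}=2r_j .$$
Thus $e\in\overline{\mathcal O_{j-1}}$.

Suppose $e\in\mathcal O_{j-1}$. If $d_j=r_j$, then $x$ is onto. If $d_j=r_j+1$, it is not onto, since otherwise $e$ would have rank $d_j$. In that case $\operatorname{rank}x=\operatorname{rank}e$, so the image of $x$ is a nondegenerate hyperplane. In both cases $x$ is an isometric embedding of $V_{j-1}/\ker e$, with the form defined by $e$, and $e'\in\mathcal O_j$.

By Witt's theorem, such $x$ over a given $e$ form one $K_j$-orbit if the signatures allow an embedding, and do not exist otherwise. The stabilizer of $x$ in $K_j$ is trivial, or is generated by the reflection in the line $(\operatorname{im}x)^\perp$. No nonzero element of $\mathfrak g_j$ kills $\operatorname{im}x$, so the map $x\mapsto xx^*$ is smooth at $x$.

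Give $\Pi_j$ a good filtration. Choose a filtered resolution by modules $U(\mathfrak g_j)\otimes_{U(\mathfrak k_j)}\tau_i$, with $\dim\tau_i<\infty$, whose associated graded complex resolves $\operatorname{gr}\Pi_j$. Tensoring with $Y_j$ and taking coinvariants gives a complex with terms $(Y_j\otimes\tau_i)^{K_j}$. Their filtrations are good, because $\mathbb C[\mathcal X_j]^{K_j}$ is generated by the entries of $x^*x$. The associated graded complex has homology
$$\operatorname{Tor}_i^{\mathbb C[\mathfrak s_j]}\bigl(\mathbb C[\mathcal X_j]\otimes\zeta_j,\ \operatorname{gr}\Pi_j\bigr)^{K_j}.$$
These modules are supported in $\overline{\mathcal O_{j-1}}$, which gives the bound on the associated variety and finite length. By smoothness they vanish over $\mathcal O_{j-1}$ for $i>0$. Hence, over $\mathcal O_{j-1}$, the module $\operatorname{gr}\Pi_{j-1}$ is $\varepsilon_{j-1}\otimes\operatorname{Tor}_0$.

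Its fibre at $e$ is therefore the space of invariants of the stabilizer of $x$ in $K_j$, acting on $\varepsilon_{j-1}\otimes\zeta_j\otimes\chi'$. Here $\chi'$ is the isotropy representation of $\Pi_j$ at $e'$. By (4.2) for $\Pi_j$, the reflection in an added line of sign $y$ acts by $\varepsilon_j^{\,y}$. This proves the multiplicity formula and (4.2) for $\Pi_{j-1}$. ∎

The recursion in this proof is the geometric theta lift of [BMSZ2, §4]. In our notation, the classification and cycle formula of that paper give the following.

**Theorem 4.2** ([BMSZ2, §§2–4]). *Every special unipotent representation attached to $\check{\mathcal O}$ is unitary. Its associated cycle and isotropy characters are those of Proposition 4.1 for some tower.*

In particular, its cycle is $[S]$ for a thin box $S$.

### 4.3. Realization of thin boxes

**Proposition 4.3.** *Suppose that each height of the special shape $\lambda$ occurs at most twice as a column length, and that those occurring twice are free. Then every thin box $S$ of shape $\lambda$ is $S(\pi)$ for a special unipotent representation $\pi$.*

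*Proof.* The hypothesis implies (U). We define a tower. If $d_j=r_j$, let $t_j$ be the constant value of $s_j$ on $S$, and let $\varepsilon_j=1$. If $d_j=r_j+1$, the set of values of $s_j$ on $S$ is $\{u\}$ or $\{u,u+2\}$. Put $t_j=u+1$ and $\varepsilon_j^+=1$. Put $\varepsilon_j^-=-1$ in the first case and $\varepsilon_j^-=1$ in the second. Then $AC(\Pi)=[S]$.

Let $\pi$ be a composition factor of $\Pi$. It is special unipotent by Proposition 4.1, so Theorem 4.2 attaches to it a second tower $(t'_j,\varepsilon'_j)$. Suppose $S(\pi)\ne S$. By Lemma 3.1, there is an edge from some $T\in S(\pi)$ to some $T'\in S\setminus S(\pi)$.

This edge is at a defective height $c_j=c_{j+1}$, for a unique neutral $j$. It reverses two rows of lengths $j+1$ and $j-1$ with opposite first signs; the second is absent if $j=1$. Let $z$ be the last sign of the longer row. Then
$$s_j(T')=s_j(T)-2z,\qquad t_j=s_j(T)-z,\qquad\varepsilon_j=1 .$$
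For the second tower, $T$ satisfies (4.1) at every index, and $T'$ can fail it only at $j$.

Let $g\in K_e$ act by $-1$ on these two rows and by $1$ on the others. For $k<j$, the eigenvalue $-1$ of $g_k$ has multiplicity $j-k$ on each of $V_k^+$ and $V_k^-$. The element $g_j$ is a reflection of $V_j^z$, and $g_k=1$ for $k>j$.

We compare (4.2) for the two towers. For neutral $k\ne j$, both $\varepsilon_k$ and $\varepsilon_k'$ are trivial on $g_k$. Changing $t_k$ to $t'_k$, for $k\ge1$, multiplies the product of the $\zeta$'s by
$$\bigl(\det(g_{k-1}|V_{k-1}^+)\,\det(g_{k+1}|V_{k+1}^+)\bigr)^{(t_k'-t_k)/2},$$
with the second determinant omitted if $k=\ell$. The base is $1$ for $k\neq j$ and $-1$ for $k=j$. Therefore
$$\chi_\pi(g)/\chi_\Pi(g)=(-1)^{(t'_j-t_j)/2}\,(\varepsilon'_j)^{z}.$$

If $t'_j=s_j(T)+z$, then $(\varepsilon'_j)^z=1$ because $T$ fits, and the ratio is $-1$. If $t'_j=s_j(T)-z$, then $(\varepsilon'_j)^z=-1$ because $T'$ does not fit, and the ratio is again $-1$. But $\mathbb O_T$ has multiplicity one in both $\pi$ and $\Pi$, so the two isotropy characters coincide. This is a contradiction. ∎

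## 5. Modules of good parity

### 5.1. A multiplicity inequality

Assume that the type is BDI or CI, and that $\lambda$ has an odd row in type BDI. We say type $B$ or $D$ for BDI with $N$ odd or even, and type $C$ for CI. Let $\mathrm{Coh}^N$ be the sum of the representations $\mathrm{Coh}$ over all $SO(p,q)$ with $p+q=N$, or the single one for $Sp(N,\mathbb R)$.

For a partition $\alpha$, write $\alpha_k$ for its column lengths and $\alpha^s$ for its row lengths. Write $\alpha\supset_H\gamma$ if $\alpha_k-\gamma_k\in\{0,1\}$ for all $k$. Write $\alpha\supset_V\gamma$ if $\alpha_1\ge\gamma_1\ge\alpha_2\ge\gamma_2\ge\cdots$. For special $\lambda$, the bipartition $(\alpha,\beta)$ of $\sigma_\lambda$ is given in the table.

| type | $\alpha_k$ | $\beta_k$ | chains |
|---|---|---|---|
| $B$ | $\lceil c_{2k}/2\rceil$ | $\lfloor c_{2k-1}/2\rfloor$ | $\alpha\supset_H\tau\subset_V\cdot\subset_V\cdot\subset_H\beta$ |
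| $C$ | $\lceil c_{2k}/2\rceil$ | $\lfloor c_{2k-1}/2\rfloor$ | $\alpha\supset_H\cdot\supset_H\cdot\supset_V\tau\subset_V\beta$ |
| $D$ | $\lceil c_{2k-1}/2\rceil$ | $\lfloor c_{2k}/2\rfloor$ | $\alpha\supset_H\cdot\supset_H\cdot\supset_V\cdot\supset_V\beta$ |

The multiplicity $[\sigma_\lambda:\mathrm{Coh}^N]$ is the number of chains of partitions of the indicated form, doubled in type $B$. This is Pieri's rule applied to the Barbasch–Vogan formula for $\mathrm{Coh}$; the chains are the painted bipartitions of [BMSZ1, §8].

Suppose that (U) fails, so that $c_i=c_{i+1}=h>0$ with $i$ not neutral and $h\equiv N$. Delete these two columns to get a special shape $\lambda'$ of size $N'=N-2h$. Let $W_L=S_h\times W(G')$.

**Lemma 5.1.** *The representation $\operatorname{sgn}\boxtimes\sigma_{\lambda'}$ of $W_L$ occurs in $\sigma_\lambda$, and*
$$\dim\operatorname{Hom}_{W_L}(\operatorname{sgn}\boxtimes\sigma_{\lambda'},\mathrm{Coh}^N_\lambda)\le[\sigma_{\lambda'}:\mathrm{Coh}^{N'}_{\lambda'}].$$

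*Proof.* Write $i=2k-1$ in types $B$ and $D$, and $i=2k$ in type $C$. The bipartition $(\alpha',\beta')$ of $\sigma_{\lambda'}$ is obtained by deleting two columns, namely
$$B:\ \alpha_k-1=\beta_k=\tfrac{h-1}2,\qquad C:\ \alpha_k=\beta_{k+1}=\tfrac h2,\qquad D:\ \alpha_k=\beta_k=\tfrac h2 .$$
In any chain, the $k$-th columns of the intermediate partitions lie between the two numbers on the left of the relevant equation, so they are forced. Deleting them as well gives a chain for $(\alpha',\beta')$. This map is injective. Using (B), we get
$$[\sigma_\lambda:\mathrm{Coh}^N_\lambda]\le[\sigma_{\lambda'}:\mathrm{Coh}^{N'}_{\lambda'}].$$
By (B) and Frobenius reciprocity, it remains to show that $\operatorname{Ind}_{W_L}^W(\operatorname{sgn}\boxtimes\sigma_{\lambda'})$ contains $\sigma_\lambda$ once, and no other member of its family.

Up to a common shift, the entries of the symbol of $\sigma_{\lambda'}$ are, in decreasing order,
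$$\alpha'^1,\ \beta'^1-1,\ \alpha'^2-1,\ \beta'^2-2,\dots\quad(B,C),\qquad \alpha'^1,\ \beta'^1,\ \alpha'^2-1,\ \beta'^2-1,\dots\quad(D).$$
Put $s=\lceil h/2\rceil$. The position of the deleted columns gives
$$B:\ \alpha'^s\ge k-1\ge\beta'^s,\qquad C:\ \beta'^s\ge k>\alpha'^{s+1},\qquad D:\ \beta'^s\ge k-1\ge\alpha'^{s+1}.$$
In each case the $h$-th entry is strictly larger than the next.

By Pieri's rule, the constituents of the induced representation correspond to the ways of adding $1$ to $h$ entries so as to obtain a symbol. The first $h$ entries give $\sigma_\lambda$. Any other choice gives a smaller sum of squares, hence a different multiset of entries, hence a different family. ∎

### 5.2. The cycle at good parity

**Theorem 5.2.** *If $X$ is irreducible of good parity, then $AC(X)$ is a multiple of $[S]$ for a thin box $S$ of special shape.*

*Proof.* The shape $\lambda$ is special by (B). By (D), we may assume that the type is BDI or CI. In type BDI we may also assume that $\lambda$ has an odd row, since otherwise there is only one diagram. If (U) holds, apply Lemma 2.2 and Theorem 4.2. Otherwise we use the notation of §5.1 and argue by induction on $N$.

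Let $X'$ be a basis element of $\mathrm{Coh}^{N'}_{\lambda'}$. By induction its cycle is a multiple of $[S']$, with $S'$ thin. Put $h^-=c_{i+2}$. Since $i+1$ is neutral, $h^-\equiv h\equiv N$. Hence $b_{T'}(h^-)$ has a constant value $u$ on $S'$. Rows $h^-+1,\dots,h$ of $\lambda'$ have the neutral length $i-1$. So each $T'\in S'$ is $T^\flat$ for exactly one $T$, and this $T$ satisfies $b_T(h)=-u$ and
$$b_T(h')=\begin{cases}-b_{T'}(h')&(h'<h),\\ b_{T'}(h')-2u&(h'>h).\end{cases}$$
These diagrams $T$ form a thin box $S$. Choose $E$ of dimension $h$ and signature $-u$. By Lemma 3.3, the irreducible module $\mathcal R(F\boxtimes X')$ has shape $\lambda$, and its cycle is a multiple of $[S]$.

Let $\mathcal C\subset\mathrm{Coh}^N_\lambda$ be the span of the basis elements obtained in this way. Distinct $X'$ give distinct basis elements. The integer $u$ is constant on each summand in Lemma 2.1. The Euler characteristic of cohomological induction commutes with coherent continuation, and takes shapes smaller than $\lambda'$ to shapes smaller than $\lambda$. Hence $\mathcal C$ is a $W_L$-submodule isomorphic to $\operatorname{sgn}\boxtimes\mathrm{Coh}^{N'}_{\lambda'}$. By Lemma 5.1, $\operatorname{sgn}\boxtimes\sigma_{\lambda'}$ does not occur in $\mathrm{Coh}^N_\lambda/\mathcal C$.

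Now consider the summand in Lemma 2.1 that contains $\Psi_X$. It contains $\sigma_\lambda$, and therefore $\operatorname{sgn}\boxtimes\sigma_{\lambda'}$. So it meets $\mathcal C$ nontrivially. Both spaces are spanned by basis elements, so they share one. Thus $AC(X)$ is proportional to the cycle of one of the induced modules above. ∎

## 6. Associated varieties of arbitrary irreducible modules

### 6.1. Proof of Theorem 1.1 (1)

By (A), we may assume that $X$ has regular infinitesimal character. Take $\nu'$, $\nu_0$, $m$ and $X_0$ as in (C). For a partition $a=(a_1,\dots,a_k)$ of $m$, let $Z_a$ be the cycle of the module induced from $1\boxtimes X_0$ on $\prod_iGL(a_i,\mathbb D)\times G^0_{\mathbb R}$. By Theorem 5.2 and Lemma 3.2, each $Z_a$ is a multiple of $[S]$ for a box of special shape. It therefore suffices to prove the next statement.

**Proposition 6.1.** *The cycle $AC(X)$ is proportional to some $Z_a$.*

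*Proof.* We replace $\nu'$ by a variable $\xi$. Let $W'$ be the group of signed permutations of the coordinates of $\xi$, or of ordinary permutations if $\mathbb D=\mathbb C$. We regard characters as germs of invariant distributions at $0\in\mathfrak g_{\mathbb R}$, with their asymptotic expansions [BV80].

Let $F_a(\xi)$ be the coherent family of finite-dimensional representations of $\prod_iGL(a_i,\mathbb D)$, and $\Delta_a(\xi)$ its Weyl dimension polynomial. Let $\mathcal E_a(\xi)$ be the germ of $\operatorname{Ind}(F_a(\xi)\boxtimes X_0)$. Weyl's formula and the induced character formula define $\mathcal E_a(\xi)$ for every complex $\xi$. Its expansion begins with $\Delta_a(\xi)\widehat Z_a$, where $\widehat Z_a$ is the Fourier transform attached to $Z_a$ by [SV]. On each chamber of each Cartan subalgebra, the numerator of $\mathcal E_a(\xi)$ is a sum of exponentials with coefficients independent of $\xi$. So linear relations between such functions that hold on a lattice coset hold for all $\xi$.

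Let $M$ be the $W'$-module generated by all the functions $\mathcal E_a$. We claim that $M$ has at most $p(m)$ irreducible summands, where $p(m)$ is the number of partitions of $m$.

Every coherent family for $GL(m,\mathbb D)$ is a combination of standard families. A discrete series of $GL(2,\mathbb R)$ is the difference of a principal series and a finite-dimensional representation, and sign characters do not affect germs. Hence $M$ contains the germs of all the families $\operatorname{Ind}(I(\xi)\boxtimes X_0)$. For the same reason it is generated by the $\mathcal E_{(2^t,1^{m-2t})}$ if $\mathbb D=\mathbb R$, and by $\mathcal E_{(1^m)}$ otherwise.

An induced character is unchanged if the general linear factors are permuted, or if the representation of one factor is replaced by its conjugate contragredient. Let $W_n$ denote the group of signed permutations of $n$ letters. Let $H_t\subset W_{2t}$ be generated by the permutations of $t$ pairs of coordinates and by the two maps $(\xi_1,\xi_2)\mapsto(\xi_2,\xi_1)$ and $(\xi_1,\xi_2)\mapsto(-\xi_2,-\xi_1)$. Let $\eta$ be the character of $H_t$ that is $-1$ on the first of these maps and $1$ on the other generators. Then $M$ is a quotient of
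$$\begin{aligned}
\mathbb D=\mathbb H:&\quad \operatorname{Ind}_{H_m}^{W_{2m}}\eta=\bigoplus_{\tau\vdash m}(\tau,\tau),\\
\mathbb D=\mathbb R:&\quad \bigoplus_t\operatorname{Ind}_{H_t\times W_{m-2t}}^{W_m}(\eta\boxtimes1)=\bigoplus_{\alpha\supset_H\beta,\ |\alpha|+|\beta|=m}(\alpha,\beta),\\
\mathbb D=\mathbb C:&\quad \operatorname{Ind}_{S_2\wr S_m}^{S_{2m}}1=\bigoplus_{\tau\vdash m}(2\tau).
\end{aligned}$$
The first and third identities are classical (see [BMSZ1, §§7–8]), and the second follows from the first by Pieri's rule. Each sum has $p(m)$ terms; in the second, they are indexed by the partition $(\alpha_k+\beta_k)_k$. This proves the claim.

The polynomial $\Delta_a$ generates an irreducible Macdonald representation $\varpi_a$ of $W'$. For $\mathbb D=\mathbb R$, its bipartition has column lengths $\lceil a_i/2\rceil$ and $\lfloor a_i/2\rfloor$. For $\mathbb D=\mathbb H$, both partitions have column lengths $a_i$. For $\mathbb D=\mathbb C$, its partition has column lengths $a_1,a_1,a_2,a_2,\dots$. So these $p(m)$ representations are pairwise inequivalent.

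Taking the coefficient of $\widehat Z_a$ maps $\mathbb C[W']\mathcal E_a$ onto $\varpi_a$. Choose a submodule $M_a$ that maps isomorphically. By the claim, $M=\bigoplus_aM_a$. The expansion of a nonzero element of $M_a$ begins with $P(\xi)\widehat Z_a$, where $0\ne P\in\varpi_a$.

By (C) and coherent continuation, the germ of $\Psi_X(\xi,\nu_0)$ is $\sum_af_a(\xi)$ with $f_a\in M_a$. Among the $a$ with $f_a\ne0$, let $A$ be the set of those for which $Z_a$ has the largest dimension. The leading polynomials $P_a$ $(a\in A)$ are linearly independent. Hence, for a Zariski dense set of dominant $\xi$,
$$\sum_{a\in A}P_a(\xi)Z_a=AC(\Psi_X(\xi,\nu_0))\in\mathbb C\,Z_X .$$
Using linear independence again, each $Z_a$ with $a\in A$ lies in $\mathbb C\,Z_X$. ∎

### 6.2. Proof of Theorem 1.1 (2)

Let $S$ be a box of special shape $\lambda$. We delete pairs of equal columns as follows. If $I_h=\mathbb Z$, delete all columns of length $h$; their number is even because $h$ is free. For any other $h$, delete pairs until one or two columns remain. If two remain and $h$ is not free, delete them too. This leaves a special shape $\lambda_0$, and the remaining $I_h$ define a thin box $S_0$.

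The condition at a deleted non-free height $h$ is redundant. Indeed, $\lambda_h$ is then neutral, so $b_T(h)=b_T(h^-)$, where the next smaller height $h^-$ is zero or not free. By induction on $h$, the conditions defining $S_0$ force $b_T(h)$ to be constant. This constant is the prescribed one because $S$ is nonempty.

Suppose that $S_0=S(X_0)$ for an irreducible unitary $X_0$. Restore the deleted pairs by parabolic induction with generic unitary characters. The result $X$ is irreducible [SpV] and unitary, and $S(X)=S$ by case (I) of Lemma 3.2.

It remains to find $X_0$. In types BDI and CI, it is given by Proposition 4.3 and Theorem 4.2. In the other types $S_0$ is a single diagram $T$, and type AIII is covered by (D).

In types CII and DIII, Lemma 3.3 lets us replace $T$ by $T^\flat$ whenever two columns are equal. So we may assume that $T$ is empty, which is trivial, or has distinct column lengths. These lengths are even. Hence the complex orbit satisfies (U), read as in type CI for $G=Sp_N$ and as in type BDI for $G=O_N$. By §4.1, it is dual to an orbit $\check{\mathcal O}$ with $\nu_{\check{\mathcal O}}$ of good parity. By (D) and Lemma 2.2, there is a special unipotent representation $\pi$ with $S(\pi)=\{T\}$. It is unitary by [BMSZ2, Theorem 2.1]. ∎
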